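\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfP}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\sfH}{\mathsf H}
\newcommand{\bs}{\backslash}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{mthm}{Theorem}
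\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal higher Kazhdan property of lattices]{The optimal higher Kazhdan property and unitary induction for non-uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible lattice in a semisimple group has the higher Kazhdan property $(T_n)$ if and only if the ambient group has it. For non-uniform lattices in simple Lie groups this replaces the real rank in a theorem of Bader and Sauer by the Vogan--Zuckerman degree, which is the optimal bound. The result also covers $S$-arithmetic groups over number fields and function fields. It follows from a Shapiro isomorphism for unitary induction from non-uniform lattices, which we prove by deforming a weight in the cusps.
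\end{abstract}

\maketitle

\section{Introduction}

Kazhdan proved that a lattice has property T if and only if the ambient group has it. It makes no difference here whether the lattice is uniform. By the Delorme--Guichardet theorem, property T says that the first cohomology with unitary coefficients vanishes, and this leads to the following notions in higher degrees.

\begin{definition}[\cite{BS}]
Let $n\ge1$. A locally compact second countable group $G$ has \emph{property $(T_n)$} if $H^j_c(G,V)=0$ for $1\le j\le n$ whenever $V$ is a unitary representation with $V^G=0$. It has \emph{property $[T_n]$} if the condition $V^G=0$ can be omitted.
\end{definition}

For a non-compact almost simple group $G$ over a local field, let $r(G)$ be the lowest degree in which a non-trivial irreducible unitary representation has non-zero continuous cohomology. Over a non-archimedean field $r(G)$ is the rank \cite{Casselman}. For Lie groups it was determined by Enright, Kumaresan and Vogan--Zuckerman, see \cite{VZ}. It is at least the real rank and often much larger. If $G$ is semisimple with almost simple factors $G_i$, we put
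\[ r(G)=\sum_i r(G_i),\qquad r_0(G)=\min_i r(G_i). \]

\begin{theorem}[Bader--Sauer {\cite[Theorems A and B]{BS}}]\label{thm:BS}
A connected semisimple Lie group $G$ with finite center has $(T_n)$ for $n<r_0(G)$. An irreducible lattice in $G$ has $(T_n)$ for $n<\min\{r_0(G),\rank G\}$.
\end{theorem}

The rank is not needed for uniform lattices. For non-uniform ones it enters through the theorem of Leuzinger and Young \cite{LY} that the filling functions are polynomial below the rank. In the dimension of the rank they become exponential. L\'opez Neumann and Paucar \cite{LP} went beyond the rank in rank one, proving $[T_3]$ for non-uniform lattices in $F_4^{-20}$. Bader, Bader, Bader and Sauer \cite{BBBS} extended the vanishing below the rank to $L^p$-coefficients.

Our first theorem removes the rank and gives the exact range. By a \emph{semisimple group} we mean a connected semisimple Lie group with finite center and no compact factors, or a product of isotropic, simply connected, almost simple groups over local fields. In positive characteristic, non-uniform lattices are assumed to be $S$-arithmetic. The conventions are fixed in \S\ref{sec:setup}.

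\begin{mthm}\label{thm:A}
Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, and let $n\ge 1$. Then
\[ \Gamma\text{ has }(T_n)\iff G\text{ has }(T_n)\iff n<r_0(G). \]
Moreover, $H^j(\Gamma,V)\cong H^j_c(G,V^\Gamma)$ for every unitary $\Gamma$-representation $V$ and every $j<r_0(G)$, where $G$ acts trivially on $V^\Gamma$.
\end{mthm}

For example, the Chevalley group $E_8(\bbZ)$ has $(T_{28})$ but not $(T_{29})$, and $\Sp_{2n}(\bbZ[i])$, $n\ge2$, has $(T_{2n-2})$ but not $(T_{2n-1})$. Theorem~\ref{thm:BS} gives $(T_7)$ and $(T_{n-1})$ for these groups.

The difficulty with a non-uniform lattice is that $H^*(\Gamma,V)$ is the cohomology of $G$ in the module $I^2_\loc(V)$ of locally square-integrable sections, which is not unitary. The unitary induction $I^2(V)$ is a proper submodule. In \cite{BS} the resulting map in cohomology is shown to be surjective below the rank. We show that it is bijective in a range given by an invariant $s(G)$ of the root system, see Definition~\ref{def:s}.

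\begin{mthm}\label{thm:B}
Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, and let $V$ be a unitary $\Gamma$-representation. The Shapiro map
\[ H^j_c\bigl(G,I^2(V)\bigr)\to H^j(\Gamma,V) \]
is bijective for $j<s(G)$ and injective for $j=s(G)$. One has $s(G)\ge r(G)\ge\rank G$.
\end{mthm}

The next result concerns Borel's comparison \cite{Borel} of the cohomologies of $G$ and $\Gamma$. For Lie groups and unitary coefficients, the restriction map is bijective below the rank by \cite[Theorem C]{BS}. For congruence groups and finite-dimensional representations of $G$, Li and Sun \cite[Theorem 1.8]{LS} reached the degree $r_0(G)$, using Franke's work on automorphic forms \cite{Franke}. For $S$-arithmetic groups there are ranges in terms of the number of places \cite{BS,BGGS}, and Sauer and Weis \cite{SW} proved polynomial filling below the archimedean rank and below $|S|$.

\begin{mthm}\label{thm:C}
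Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, and let $V$ be a unitary $G$-representation. The restriction map $H^j_c(G,V)\to H^j(\Gamma,V)$ is injective for $j\le s(G)$. If the characteristic is zero or $G$ has property T, then it is bijective for $j<r(G)$.
\end{mthm}

For a unitary $\Gamma$-representation $V$, let $V_0$ be the subspace of $G$-continuous vectors \cite[Definition 5.11]{BS}. It is the sum over $i$ of the largest subrepresentations that extend continuously to $G/G_i$, and the action on $V_0$ extends to $G$.

\begin{mthm}\label{thm:D}
Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, let $V$ be a unitary $\Gamma$-representation, and let $j<r(G)$. Then the reduced cohomology $\bar H^j(\Gamma,V_0^\perp)$ vanishes. If $G$ has property T, then $H^j(\Gamma,V_0^\perp)=0$ and the natural map $H^j_c(G,V_0)\to H^j(\Gamma,V)$ is bijective.
\end{mthm}

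The first assertion extends Shalom's theorem on the reduced first cohomology \cite{Shalom} to higher degrees, for these lattices. The second improves the range in \cite[Theorem D]{BS}. It also proves \cite[Conjecture 8]{survey} for unitary coefficients and $S$-arithmetic lattices in groups with property T.

\begin{remark}
We do not remove property T from the second assertion of Theorem~\ref{thm:D}. That is \cite[Conjecture 1.5]{BS}, which already in degree one involves the spectral gap conjecture discussed in \cite{survey}. Optimality of the range is claimed only for Theorem~\ref{thm:A}.
\end{remark}

\subsection{Further applications}
A totally disconnected semisimple group has no higher cohomology with trivial coefficients. So Theorem~\ref{thm:A} shows that an arithmetic lattice in an almost simple group of rank $d\ge2$ over a local field of positive characteristic has $[T_{d-1}]$, as expected in \cite[Remark 3]{survey}. For instance, $\SL_n(\bbF_q[t])$ has $[T_{n-2}]$. For related work on twin building lattices see \cite{Marchionna}.

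If $G$ is a Lie group without Hermitian factors and $r_0(G)\ge3$, then $H^1_c(G,\bbC)=H^2_c(G,\bbC)=0$. Its irreducible lattices therefore have $[T_2]$, and they are Frobenius stable by \cite[Theorem 1.2]{DGLT}. This applies to non-uniform lattices of rank two such as $G_2(\bbZ)$ and $\Sp_4(\bbZ[i])$.

\subsection{Structure of the paper}
The proof of Theorem~\ref{thm:B} interpolates between $I^2(V)$ and $I^2_\loc(V)$ by weights $e^{tf}$, where $f$ measures the height in the cusps. Weighted $L^2$-complexes were used for finite-dimensional coefficients by Zucker \cite{Zucker} and Franke \cite{Franke}. Their analysis relies on constant terms along unipotent subgroups. These are not available for a general $V$, and we use ultrapowers, as in \cite{BS}, together with the imprimitivity theorem.

Notation is fixed in \S\ref{sec:setup}. In \S\ref{sec:parabolic} we prove a vanishing theorem for parabolic subgroups. It is modelled on \cite[Theorem 1.4]{LS}, but the unipotent radical may act non-trivially. The real case uses a contraction argument in the spirit of Pansu \cite{Pansu}. The non-archimedean case uses a measurable Solomon--Tits theorem, an idea taken from Monod \cite{Monod} and from the opposition complex in \cite{BBBS}.

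In \S\ref{sec:height} we construct $f$, a version of the Harder--Narasimhan height (cf.~\cite{BKW}), and a chain map that lowers it, in the manner of Bieri and Renz \cite{BR}. In \S\ref{sec:weighted} we show that the weighted cohomology does not depend on $t$ in low degrees. The main theorems are deduced in \S\ref{sec:proofs}. Appendix~\ref{sec:appendix} contains the inequality $s(G)\ge r(G)$.

\section{Notation and setup}\label{sec:setup}

\subsection{Groups and lattices}
A \emph{semisimple group} $G$ is a non-trivial group of one of two kinds:
\begin{enumerate}[(a)]
\item a connected semisimple Lie group with finite center and no compact factors;
\item a product $\prod_{i=1}^l\bfG_i(F_i)$, where the $F_i$ are local fields of the same characteristic and $\bfG_i$ is a simply connected, absolutely almost simple, isotropic $F_i$-group.
\end{enumerate}
Its almost simple factors are $G_1,\dots,G_l$. In case (a), pulling back to a finite cover does not change any cohomology group considered here, so we assume $G=G_1\times\dots\times G_l$. Complex groups are regarded as real Lie groups. We write $X=\prod X_i$, where $X_i$ is the symmetric space or the Bruhat--Tits building of $G_i$, and we fix a base point $o$ with special components.

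A lattice is \emph{irreducible} if its image in every $G/G_i$ is dense. In positive characteristic we require of a non-uniform lattice that it be $S$-arithmetic. This means that $G=\prod_{v\in S}\bfG(k_v)$ for a simply connected, absolutely almost simple, isotropic group $\bfG$ over a global field $k$, and that the lattice is commensurable with $\bfG(\mathcal O_S)$. Compare the arithmeticity theorem \cite[Chapter IX]{Margulis}.

Let $G$ be almost simple. We fix a minimal parabolic subgroup $B$ and a maximal split torus in it, with real cocharacter space $\fa$ and simple roots $\Psi\subset\fa^*$. For $\mu,\nu\in\fa^*$ we write $\nu\ge\mu$ if $\nu(Y)\ge\mu(Y)$ for all dominant $Y\in\fa$. Continuous homomorphisms from a parabolic subgroup $P\supset B$ to $\bbR$ are regarded as elements of $\fa^*$. An example is $\rho_P$, half the sum of the roots in the unipotent radical of $P$, counted with multiplicity. If $P\ne G$, the highest root occurs in this sum. Hence
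\begin{equation}\label{eq:positive}
\rho_P(Y)>0\quad\text{for all dominant }Y\ne0 .
\end{equation}
If $G$ is a Lie group, $AN\subset B$ is the Iwasawa subgroup, with Lie algebra $\fa\oplus\fn$.

\begin{definition}\label{def:s}
For an almost simple Lie group $G$, let $s(G)$ be the least $q$ such that $\nu\ge\rho_P$ for some $\fa$-weight $\nu$ of $H_q(\fn,\bbC)$ and some proper parabolic subgroup $P\supset B$. For a non-archimedean almost simple group put $s(G)=\rank G$. In general put $s(G)=\sum_i s(G_i)$.
\end{definition}

For instance, $s(\SO(n,1))=\lceil (n-1)/2\rceil$, whereas $r(\SO(n,1))=1$.

\subsection{Cohomology and induction}
Banach spaces are separable, apart from ultrapowers. We use the following facts about continuous cohomology with Fr\'echet coefficients, see \cite{Blanc} and \cite[Chapter IX]{BW}. Short exact sequences of modules give long exact sequences. Shapiro's lemma holds for induction from a closed subgroup, both with continuous and with locally square-integrable functions \cite[Th\'eor\`eme 8.7]{Blanc}. Restriction to a closed cocompact subgroup of finite covolume has a left inverse, the transfer, which is natural in the coefficients.

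For a unitary representation $V$ of a lattice $\Gamma<G$, let $I^2_\loc(V)$ be the space of locally square-integrable functions $F\colon G\to V$ with $F(\gamma g)=\gamma F(g)$. The group $G$ acts by right translation. Let $I^2(V)$ be the subspace of functions that are square-integrable on $\Gamma\bs G$. The \emph{Shapiro map} is the continuous map
\[ H^*_c(G,I^2(V))\to H^*_c(G,I^2_\loc(V))\cong H^*(\Gamma,V). \]
If $V$ is a $G$-representation, then $I^2(V)\cong V\oplus\bigl(L^2_0(\Gamma\bs G)\,\bar\otimes\,V\bigr)$, and on the first summand the Shapiro map is the restriction map.

\subsection{Cellular cochains}\label{subsec:cells}
If $G_i$ is non-archimedean, put $\Lambda_i=G_i$. If $G_i$ is a Lie group, let $\Lambda_i$ be the preimage of a torsion-free uniform lattice in its adjoint group, and choose a $\Lambda_i$-invariant triangulation of $X_i$. Then $\Lambda=\prod\Lambda_i$ is unimodular and cocompact in $G$. It acts on the product cell complex $X$ with finitely many orbits of cells. The stabilizer $\Lambda_\sigma$ of a cell $\sigma$ is compact and open, and it fixes $\sigma$ pointwise. We orient the cells invariantly. When a function on $X$ is evaluated at a cell, we mean its value at the barycenter.

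For a Fr\'echet $\Lambda$-module $E$, the cellular cochains of $X$ with values in $E$ form a resolution of $E$ by modules induced from compact subgroups. Hence
\[ C^*(E)=\Hom_\Lambda(C_*(X),E) \]
computes $H^*_c(\Lambda,E)$. If $E$ is unitary, $C^j(E)$ is a Hilbert space with
\[ \norm u^2=\sum_\sigma\operatorname{vol}(\Lambda_\sigma)^{-1}\norm{u(\sigma)}^2, \]
where $\sigma$ runs over orbit representatives. Consider an operator given by an equivariant matrix, indexed by cells, with finitely many non-zero entries in each row. By unimodularity, its adjoint is given by the adjoint matrix.

We have $d=\sum d_i$, where $d_i$ is the differential in the $i$-th factor with the Koszul sign. For $i\ne k$, the operator $d_i$ anticommutes with $d_k$ and $d_k^*$. So the Laplacian is
\begin{equation}\label{eq:laplace}
\Delta=dd^*+d^*d=\sum_i\Delta_i,\qquad\Delta_i=d_id_i^*+d_i^*d_i\ge0,
\end{equation}
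and each $\Delta_i$ preserves the multidegree $(j_1,\dots,j_l)$.

\begin{prop}\label{prop:G}
Let $U$ be a unitary representation of a semisimple group $G$.
\begin{enumerate}[(1)]
\item If $U^G=0$, then $H^j_c(G,U)=0$ for $j<r_0(G)$.
\item If $U^{G_i}=0$ for all $i$, then $\bar H^j_c(G,U)=0$ for $j<r(G)$.
\item If no $G_i$ has almost invariant vectors in $U$, then $H^j_c(G,U)=0$ for $j<r(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
In characteristic zero this is \cite[Theorems 3.16, 3.18, 5.6 and 5.8]{BS}. We adapt the argument to positive characteristic, where $\Lambda=G$.

First let $G$ be almost simple and $0<j<\rank G$. We claim that $\Delta\ge c$ on $C^j(U)$ for some $c>0$ independent of $U$. Otherwise an ultraproduct contains a non-zero harmonic $j$-cochain. Its values have open stabilizers, so they generate a separable unitary representation. Disintegrating, we obtain a non-zero harmonic $j$-cochain in an irreducible representation. But irreducible unitary representations have cohomology only in the degrees $0$ and $\rank G$ \cite[XI.3.9]{BW}. This proves the claim. In degree $0$, the operator $\Delta$ is injective if there are no invariant vectors, and invertible if there are no almost invariant vectors.

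In general, if $0<\sum j_i<r_0(G)$ then $0<j_i<\rank G_i$ for some $i$. If $\sum j_i<r(G)$ then $j_i<\rank G_i$ for some $i$. By \eqref{eq:laplace}, in the positive degrees of (1) and in all degrees of (3) the Laplacian is invertible, and in (2) it is injective. The assertions follow.
\end{proof}

\section{Cohomology of parabolic subgroups}\label{sec:parabolic}

In this section $G$ is almost simple. Let $\chi$ be a continuous homomorphism from a group $P$ to $\bbR$. A continuous representation of $P$ on a Banach space $E$ is \emph{$\chi$-isometric} if $\norm{pv}=e^{\chi(p)}\norm v$ for all $p\in P$ and $v\in E$. The aim is the following theorem.

\begin{theorem}\label{thm:parabolic}
Let $P\supset B$ be a proper parabolic subgroup and let $\chi\colon P\to\bbR$ satisfy $\chi\ge\rho_P$. Then $H^j_c(P,E)=0$ for every $\chi$-isometric $P$-module $E$ and every $j<s(G)$.
\end{theorem}

Only Hilbert spaces occur in the application. Allowing Banach spaces makes it possible to pass to a smaller group.

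\begin{lemma}\label{lem:cocompact}
Let $Q<P$ be closed and cocompact. If all $\chi$-isometric $Q$-modules have vanishing cohomology in degrees less than $n$, then so do all $\chi$-isometric $P$-modules.
\end{lemma}

\begin{proof}
Let $E$ be a $\chi$-isometric $P$-module. The space $C(P/Q,E)$, with the diagonal action and the supremum norm, is $\chi$-isometric. So is its quotient $E'$ by the constant functions. By Shapiro's lemma there is an exact sequence
\[ H^{j-1}_c(P,E')\to H^j_c(P,E)\to H^j_c(Q,E). \]
Now use induction on $j$.
\end{proof}

\subsection{The archimedean case}

\begin{prop}\label{prop:real}
Let $G$ be a Lie group and let $E$ be a $\chi$-isometric $AN$-module. Suppose that no weight $\nu$ of $H_q(\fn,\bbC)$ with $q\le j$ satisfies $\nu\ge\chi$. Then $H^j_c(AN,E)=0$.
\end{prop}

\begin{proof}
Put $\fb=\fa\oplus\fn$. By van Est's theorem $H^j_c(AN,E)=H^j(\fb,E^\infty)$, where $E^\infty$ denotes the smooth vectors. We identify $v\in E$ with the function $x\mapsto xv$, viewed as an $E$-valued distribution on $AN$. The group acts on distributions by right translation and $\fb$ acts by differentiation. This extends the actions on $E$ and $E^\infty$. Let $\calE=U(\fb)E$, a space of distributions that contains $E^\infty$.

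\emph{Step 1. If $Y\in\fa$ is dominant and $c<\chi(Y)$, then $Y-c$ is bijective on $\calE$.}
The space $\calE$ is spanned by elements $Dv$, where $v\in E$ and $D\in U(\fb)$ is an $\fa$-weight vector. The weight $\mu$ of $D$ satisfies $\mu(Y)\ge0$. We have
\[ e^{c\tau}\exp(-\tau Y)Dv=D\bigl(e^{(c-\mu(Y))\tau}\exp(-\tau Y)v\bigr), \]
and the vector in brackets has norm at most $e^{(c-\chi(Y))\tau}\norm v$ for $\tau\ge0$. Therefore $\int_0^\infty e^{c\tau}\exp(-\tau Y)\,d\tau$ converges on $\calE$, maps $\calE$ to itself, and is inverse to $Y-c$.

\emph{Step 2. $H^j(\fb,\calE)=0$.}
Evaluate the weights of $\wedge^*\fn$ on a regular dominant element. This gives a finite filtration of the complex $\Hom(\wedge^*\fa\otimes\wedge^*\fn,\calE)$. The part of the differential that comes from the action of $\fn$ on $\calE$ strictly raises the filtration, and the other parts preserve the weight. So the graded complex is the one for the module $\calE$ with $\fn$ acting trivially. Its cohomology in degree $j$ is
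\[ \bigoplus_{p+q=j}\ \bigoplus_\nu H^p\bigl(\fa,\Hom(H_q(\fn,\bbC)_\nu,\calE)\bigr). \]
For each $\nu$ that occurs there is a dominant $Y$ with $\nu(Y)<\chi(Y)$. It acts on the corresponding coefficient module as $Y-\nu(Y)$, which is bijective by Step~1. It also acts as zero on the cohomology of the abelian Lie algebra $\fa$. Hence every summand vanishes.

\emph{Step 3.} Let $z$ be a $j$-cocycle with values in $E^\infty$. By Step~2, $z=dy$ for a cochain $y$ with values in $\calE$. Choose $\varphi\in C_c^\infty(AN)$ of integral one and put $\varphi*y=\int\varphi(x)\,xy\,dx$. Integration by parts shows that $\varphi*y$ has values in $E^\infty$, and $d(\varphi*y)=\varphi*z$. Cartan's formula gives
\[ \exp(Z)z-z=d\int_0^1\exp(\tau Z)\iota_Zz\,d\tau\qquad(Z\in\fb). \]
Since $\exp\colon\fb\to AN$ is a diffeomorphism, we can integrate this against $\varphi$. Thus $\varphi*z-z$, and hence $z$, is a coboundary with values in $E^\infty$.
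\end{proof}

\subsection{The non-archimedean case}
Here we use Moore's measurable cohomology of Polish modules. It has long exact sequences and satisfies Shapiro's lemma for induction by measurable functions \cite{Moore}. For Banach modules it agrees with continuous cohomology \cite[Theorem A]{AM}.

\begin{prop}\label{prop:padic}
Let $G$ be non-archimedean of rank $n$, and suppose that $\chi(Y)>0$ for all dominant $Y\ne0$. Then $H^j_c(B,E)=0$ for every $\chi$-isometric $B$-module $E$ and every $j<n$.
\end{prop}

\begin{proof}
Identify the standard apartment $\Sigma$ of the spherical building of $G$ with the unit sphere of $\fa$, so that $B$ fixes the dominant chamber. For $J\subsetneq\Psi$ let $\sigma_J$ be the face of the antidominant chamber on which the roots in $J$ vanish, and let $\sigma_\Psi$ be the empty simplex. The orbit $B\sigma_J$ is open and conull in $G\sigma_J$. The stabilizer $B_J$ of $\sigma_J$ in $B$ is the intersection of $B$ with the standard Levi subgroup of type $J$. Consider the complex of measurable cochains on the building,
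\begin{equation}\label{eq:tits}
0\to E\to K^0\to\dots\to K^{n-1},\qquad K^k=\prod_{|J|=n-1-k}L^0(G\sigma_J,E).
\end{equation}

The $B$-module $L^0(G\sigma_J,E)$ is induced from the $B_J$-module $E$. For $J\neq\Psi$, the hypothesis on $\chi$ gives a central element $z\in B_J$ with $\chi(z)<0$. Then $1-z$ is invertible on $E$ and acts as zero on $H^*(B_J,E)$. Hence $H^*(B,K^k)=0$ for all $k$.

We claim that \eqref{eq:tits} is exact at $K^k$ for $k\le n-2$. For $J\ne\emptyset$, the subcomplex
\[ \Sigma_J=\{Y\in\Sigma\mid\alpha(Y)\ge0\text{ for all }\alpha\in J\} \]
is contractible and is fixed pointwise by $B_J$. It contains $\sigma_J$, and it contains $\Sigma_{J'}$ for $J'\supset J$. By induction on the dimension there are integral chains $c(\sigma_J)$ in $\Sigma_J$ with
\[ \partial c(\sigma_J)+c(\partial\sigma_J)=\sigma_J\qquad(J\ne\emptyset), \]
where $\partial$ is the augmented boundary. Let $\phi$ be a Borel representative of a cocycle in $K^k$. By Fubini's theorem there is $g\in G$ such that $\phi(gx\,\partial c(\sigma_J))=0$ for almost all $x\in B$ and all $J$ with $|J|=n-1-k$. Define
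\[ \psi(gx\sigma_{J'})=\phi(gx\,c(\sigma_{J'}))\qquad(x\in B,\ |J'|=n-k). \]
This is well defined because $B_{J'}$ fixes $c(\sigma_{J'})$. It is an element of $K^{k-1}$, or of $E$ if $k=0$, because $gB\sigma_{J'}$ is conull. For almost all $x$ we have $\phi(gx\sigma_J)=\psi(gx\,\partial\sigma_J)$. So $\phi=d\psi$, which proves the claim.

Put $Z^0=E$ and $Z^{k+1}=K^k/Z^k$ for $k\le n-2$. By the claim, $Z^k$ is identified with the closed subgroup of cocycles in $K^k$ for $k\le n-2$, and $Z^{n-1}$ injects into $K^{n-1}$. For $j<n$, dimension shifting gives $H^j(B,E)\cong H^0(B,Z^j)\subset H^0(B,K^j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parabolic}]
For a Lie group, apply Lemma~\ref{lem:cocompact} with $Q=AN$ and Proposition~\ref{prop:real}. The hypothesis of the latter holds for $j<s(G)$ because $\nu\ge\chi$ implies $\nu\ge\rho_P$. In the non-archimedean case, apply Lemma~\ref{lem:cocompact} with $Q=B$ and Proposition~\ref{prop:padic}, using \eqref{eq:positive}.
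\end{proof}

\section{Height functions of non-uniform lattices}\label{sec:height}

We now return to a semisimple group $G$. In \S\ref{subsec:height} we construct a function on $\Gamma\bs X$ that looks like a Busemann function far out in the cusps. In \S\ref{subsec:push} we construct a chain map that lowers it.

\subsection{Construction of the height}\label{subsec:height}
For $\xi\in\partial X_i$, let $b_\xi$ be the Busemann function, which decreases towards $\xi$. A function $b$ on $X$ is \emph{admissible} if, up to a constant,
\[ b=b_1+\dots+b_l,\qquad b_i=-c_ib_{\xi_i},\quad c_i>0,\quad\xi_i\in\partial X_i. \]
The stabilizer $P_i$ of $\xi_i$ is a proper parabolic subgroup of $G_i$, and
\begin{equation}\label{eq:busemann}
b_i(px)=b_i(x)+\lambda_i(p)\qquad(p\in P_i)
\end{equation}
for a homomorphism $\lambda_i\colon P_i\to\bbR$. If $P_i\supset B$, then $\lambda_i$ is dominant, and in particular $\lambda_i\ge0$.

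\begin{definition}
A \emph{height function} for a lattice $\Gamma<G$ is a $\Gamma$-invariant Lipschitz function $f\colon X\to[0,\infty)$ that is proper on $\Gamma\bs X$ and has the following property. If $g_n\in G$ and $f(g_no)\to\infty$, then every locally uniform limit of the functions $x\mapsto f(g_nx)-f(g_no)$ is admissible.
\end{definition}

\begin{prop}\label{prop:height}
Every non-uniform irreducible lattice has a subgroup of finite index that admits a height function.
\end{prop}

\begin{proof}
Suppose that $G$ is a Lie group of rank one. By \cite{GR} there is an invariant family of disjoint horoballs in $X$, falling into finitely many orbits, such that the lattice acts cocompactly on the complement and each horoball stabilizer acts cocompactly on the bounding horosphere. The distance to the complement is a height function. Non-archimedean groups of characteristic zero have only uniform lattices.

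In all other cases the lattice is $S$-arithmetic, by assumption or by Margulis' theorem \cite[IX.1.11]{Margulis}. The underlying group $\bfG$ over the global field $k$ is $k$-isotropic, as the lattice is non-uniform. So no $\bfG(k_v)$ is compact. Only the action on $X$ matters, and we may take
\[ G=\prod_{v\in S}\bfG(k_v),\qquad\Gamma=\bfG(k)\cap\prod_{v\notin S}K_v, \]
where $K=\prod K_v$ is a maximal compact subgroup of $\bfG(\bbA)$ adapted to a minimal $k$-parabolic subgroup $\bfP_0$, and $K_v$ fixes $o_v$.

Let $\fa_k$ be the real cocharacter space of a maximal $k$-split torus in $\bfP_0$. Give it an inner product invariant under the Weyl group $W$. Let $\fa_k^+$ be the closed dominant chamber, and let $\sfH=\sum_v\sfH_v\colon\bfG(\bbA)\to\fa_k$ be the Iwasawa projection for $\bfG(\bbA)=\bfP_0(\bbA)K$. We need two facts from reduction theory, see \cite[I.2]{MW}.
\begin{enumerate}[(R1)]
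\item There is $C$ such that each coset in $\bfG(k)\bs\bfG(\bbA)$ contains an element $g$ with $\sfH(g)$ at distance at most $C$ from $\fa_k^+$. Sets on which $\sfH$ is bounded are relatively compact modulo $\bfP_0(k)$.
\item There is $C$ such that $\langle\lambda,\sfH(\gamma g)\rangle\le\langle\lambda,w\sfH(g)\rangle+C$ for all $g\in\bfG(\bbA)$, all unit vectors $\lambda\in\fa_k^+$, all $w\in W$ and all $\gamma\in\bfP_0(k)w\bfP_0(k)$.
\end{enumerate}
For (R2), write $\gamma=p_1wp_2$. Then $\sfH(\gamma g)=w\sfH(g)+\sfH(wn)$ for some $n$ in the adelic unipotent radical of $\bfP_0$, and $\langle\lambda,\sfH(wn)\rangle$ is bounded above uniformly in $n$.

The map $\sfH_v$ extends from the orbit of $o_v$ to a Lipschitz map $X_v\to\fa_k$. For a building, use the retraction from a chamber at infinity whose stabilizer lies in $\bfP_0(k_v)$. Let $0\ne\lambda\in\fa_k^+$, and let $\bfP_\lambda$ be the parabolic subgroup it defines. Then $\langle\lambda,\sfH_v\rangle$ is a negative multiple of a Busemann function whose center has stabilizer $\bfP_\lambda(k_v)$. For $g\in\bfG(\bbA)$ and $x\in X$ put
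\begin{align*}
\sfH(g,x)&=\sum_{v\in S}\sfH_v(g_vx_v)+\sum_{v\notin S}\sfH_v(g_v),\\
f(g,x)&=\sup\bigl\{\langle\lambda,\sfH(\gamma g,x)\rangle\bigm|\gamma\in\bfG(k),\ \lambda\in\fa_k^+,\ |\lambda|=1\bigr\}.
\end{align*}
These functions are Lipschitz in $x$, uniformly in $g$, and $f(g,x)$ depends only on the coset $\bfG(k)g$. For $g$ as in (R1), we obtain from (R2) that
\begin{equation}\label{eq:norm}
f(g,o)=|\sfH(g)|+O(1).
\end{equation}
Hence $f(x)=f(1,x)$ is finite, Lipschitz, $\Gamma$-invariant, bounded below and proper on $\Gamma\bs X$. We have $f(gx)=f(g,x)$ for $g\in G$.

It remains to find the limits. Let $g_n\in\bfG(\bbA)$ be as in (R1), with $f(g_n,o)\to\infty$. Write $g_n=p_n\kappa_n$ with $p_n\in\bfP_0(\bbA)$ and $\kappa_n\in K$. After passing to a subsequence, $\kappa_n\to\kappa$ and $\sfH(g_n)/|\sfH(g_n)|\to\lambda\in\fa_k^+$. Fix $x\in X$ and put
\[ D_n(\gamma,\mu)=\langle\mu,\sfH(\gamma g_n,x)-\sfH(\gamma g_n,o)\rangle. \]
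Let $(\gamma_n,\lambda_n)$ realize the supremum $f(g_n,x)$ up to $1/n$, and let $\gamma_n\in\bfP_0(k)w_n\bfP_0(k)$. By \eqref{eq:norm} and (R2),
\[ \langle\lambda_n,w_n\sfH(g_n)\rangle\ge|\sfH(g_n)|-O(1). \]
So $\lambda_n-w_n\lambda\to0$. The only dominant point of the finite set $W\lambda$ is $\lambda$. Thus $\lambda_n\to\lambda$, and $w_n\lambda=\lambda$ for large $n$. In particular $\gamma_n\in\bfP_\lambda(k)$ for large $n$. The vector $\sfH(\gamma_ng_n,x)-\sfH(\gamma_ng_n,o)$ is bounded. Using \eqref{eq:busemann} we get
\[ D_n(\gamma_n,\lambda_n)=D_n(\gamma_n,\lambda)+o(1)=D_n(1,\lambda)+o(1). \]
The same holds for a pair $(\gamma_n',\lambda_n')$ that realizes $f(g_n,o)$ up to $1/n$. Since
\[ D_n(\gamma'_n,\lambda'_n)-1/n\le f(g_n,x)-f(g_n,o)\le D_n(\gamma_n,\lambda_n)+1/n, \]
the middle term converges to
\[ \lim_n D_n(1,\lambda)=\sum_{v\in S}\langle\lambda,\sfH_v(\kappa_vx_v)-\sfH_v(o_v)\rangle. \]
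This is an admissible function of $x$. Adding a constant to $f$ makes it non-negative.
\end{proof}

Fix a height function $f$, with Lipschitz constant $L$. Let $\calL$ be the space of $L$-Lipschitz functions on $X$ modulo constants, with the topology of locally uniform convergence. It is compact and metrizable, and $G$ acts on it by $b\mapsto b\circ g$. The map $g\mapsto f\circ g$ from $\Gamma\bs G$ to $\calL$ is continuous and equivariant. Let $\Omega\subset\calL$ be the set of its limit points at infinity. Then $\Omega$ is compact and $G$-invariant, and it consists of admissible functions. Every neighborhood of $\Omega$ contains $f\circ g$ as soon as $f(go)$ is large enough.

\subsection{Lowering the height}\label{subsec:push}

\begin{lemma}\label{lem:sublevel}
The sublevel sets of an admissible function are non-empty and have trivial reduced homology in degrees at most $s(G)-2$.
\end{lemma}

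\begin{proof}
Suppose that $X_1$, say, is a symmetric space. Then $b_1$ is the first coordinate of a homeomorphism $X_1\cong\bbR\times\bbR^m$, so the sublevel sets of $b$ are contractible. If there is no such factor, then $X$ is a thick Euclidean building of dimension $s(G)$. The sublevel sets are complements of horoballs whose center does not lie in the boundary of a proper subproduct. Such sets are $(\dim X-2)$-connected by a theorem of Bux and Wortman \cite[Theorem 7.7]{BuxW}.
\end{proof}

\begin{lemma}\label{lem:push}
For $b\in\calL$ and $0\le j<s(G)$ there are linear maps $T_b\colon C_j(X)\to C_j(X)$ and $\Pi_b\colon C_j(X)\to C_{j+1}(X)$ with the following properties.
\begin{enumerate}[(1)]
\item $T_b$ is a chain map and $\partial\Pi_b+\Pi_b\partial=1-T_b$.
\item $T_{b\circ h}=h^{-1}T_bh$ and $\Pi_{b\circ h}=h^{-1}\Pi_bh$ for $h\in\Lambda$. The matrix entries are uniformly bounded Borel functions of $b$, and they vanish for cells whose distance exceeds a fixed constant.
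\item For each cell $\sigma$ of dimension less than $s(G)$ and all $b$ in some neighborhood of $\Omega$, every cell $\tau$ occurring in $T_b\sigma$ satisfies $b(\tau)\le b(\sigma)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ bound the oscillation of all $b\in\calL$ on closed cells. We prove by induction on $j<s(G)$ that for every $R$ there is an augmentation-preserving chain map $T_b$ on the $j$-skeleton that satisfies (2), and (3) with $R$ in place of $1$.

Suppose $j\ge1$, and take such a map on the $(j-1)$-skeleton for $R'=R+3D+2$. Let $\sigma$ be one of finitely many representatives of the orbits of $j$-cells. The cycles $z_b=T_b\partial\sigma$ lie in a finite subcomplex $Z$ that does not depend on $b$. For $b_0\in\Omega$, let $Z(b_0)\subset Z$ be generated by the cells $\tau$ with $b_0(\tau)\le b_0(\sigma)-R'+D+1$. It contains $z_b$ for all $b$ near $b_0$, and it lies in the set $\{b_0\le b_0(\sigma)-R'+2D+1\}$. By Lemma~\ref{lem:sublevel}, each reduced $(j-1)$-cycle of $Z(b_0)$ bounds a chain of closed cells that meet this set. Choose the fillings linearly. They involve finitely many cells $\tau$, all with $b_0(\tau)\le b_0(\sigma)-R-1$. Hence these cells satisfy $b(\tau)\le b(\sigma)-R$ for $b$ near $b_0$.

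Cover $\Omega$ by finitely many such neighborhoods. On each piece of a subordinate Borel partition of their union, use the corresponding linear filling. For the remaining $b$, use any linear filling in $X$ of the cycles in $Z$. This gives a bounded Borel family $y_b$, supported in a finite subcomplex, with $\partial y_b=z_b$. For $j=0$ we obtain $y_b$ in the same way, by choosing for each $b_0$ a vertex $\tau$ with $b_0(\tau)\le b_0(\sigma)-R-1$. Now put
\[ T_b\sigma=\int_{\Lambda_\sigma}h\,y_{b\circ h}\,dh,\qquad T_b(h\sigma)=h\,T_{b\circ h}\sigma\quad(h\in\Lambda), \]
using the Haar probability measure. Since $hz_{b\circ h}=z_b$ for $h\in\Lambda_\sigma$, this is a chain map. It satisfies (2). It satisfies (3) because $\Lambda_\sigma$ is compact and $\Omega$ is invariant. This completes the induction.

Finally, construct $\Pi_b$ inductively. Fill the cycle $\sigma-T_b\sigma-\Pi_b\partial\sigma$ by a linear filling map in the contractible complex $X$, and average in the same way.
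\end{proof}

\section{Weighted cohomology of lattices}\label{sec:weighted}

Let $\Gamma$ be a non-uniform lattice with a height function $f$, and let $V$ be a unitary $\Gamma$-representation. We write
\[ C^*_0=C^*(I^2(V)),\qquad C^*_\infty=C^*(I^2_\loc(V)). \]
A cochain is a $V$-valued function $u(g,\sigma)$ of $g\in G$ and a cell $\sigma$, with $u(\gamma g,\sigma)=\gamma u(g,\sigma)$ and $u(gh,\sigma)=u(g,h\sigma)$ for $\gamma\in\Gamma$ and $h\in\Lambda$. Functions of $f$ act on cochains through multiplication by their values at $g\sigma$. For $0\le t<\infty$ put $C^*_t=e^{tf}C^*_0$, with the Hilbert norm transported from $C_0^*$. These spaces increase with $t$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:quotient}
The complex $C^*_\infty/C^*_0$ is exact in all degrees $j<s(G)$.
\end{theorem}

A \emph{local operator} is an operator of the form
\[ (Au)(g,\sigma)=\sum_\tau a(g,\sigma,\tau)\,u(g,\tau). \]
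Here $a$ is a bounded scalar Borel function with $a(\gamma gh,\sigma,\tau)=a(g,h\sigma,h\tau)$, and it vanishes when the distance between $\sigma$ and $\tau$ exceeds some constant. Local operators act on $C_\infty^*$ and are bounded on $C_0^*$. They are closed under products and adjoints. The operator $e^{-tf}Ae^{tf}$ is local, with kernel
\begin{equation}\label{eq:kernel}
a(g,\sigma,\tau)\,e^{t(f(g\tau)-f(g\sigma))}.
\end{equation}
Hence $A$ is bounded on each $C_t^*$, and its norm there is continuous in $t$. In particular, each $C_t^*$ is a subcomplex of $C^*_\infty$.

Let $p_R$ be the projection given by the indicator function of $\{f\ge R\}$. Since $f$ is proper, $A(1-p_R)$ and $(1-p_R)A$ map $C_\infty^*$ into $C_0^*$ for every local $A$. Thus $p_R$ acts as the identity on every quotient $C^*_{t''}/C^*_{t'}$ with $0\le t'<t''\le\infty$.

\subsection{The spectral gap at infinity}
Let $d_t=e^{-tf}de^{tf}$, acting on $C^*_0$.

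\begin{prop}\label{prop:gap}
For $0\le t<\infty$ and $j<s(G)$ there are $c,R>0$ such that
\[ \norm{d_tu}^2+\norm{d_t^*u}^2\ge c\norm u^2\qquad\text{for all }u\in p_RC_0^j. \]
\end{prop}

\begin{proof}
Suppose not. Then there are unit vectors $u_n\in p_nC_0^j$ with $d_tu_n\to0$ and $d_t^*u_n\to0$. We will construct a non-zero cohomology class that contradicts Theorem~\ref{thm:parabolic}.

\emph{Step 1. Passage to infinity.}
Let $\pi$ be the action of $\Lambda$ on $I^2(V)$. For $\phi\in C(\calL)$, let $M(\phi)$ be multiplication by the function $g\mapsto\phi(f\circ g)$. Writing $\phi^g(b)=\phi(b\circ g)$, we have
\[ \pi(h)M(\phi)\pi(h)^{-1}=M(\phi^h). \]
For $x,y\in X$ let $e(x,y)$ be the image under $M$ of the function $b\mapsto e^{t(b(x)-b(y))}$. Then
\begin{equation}\label{eq:dt}
(d_tu)(\sigma)=\sum_\tau[\sigma:\tau]\,e(\tau,\sigma)\,u(\tau),
\end{equation}
where $[\sigma:\tau]$ is the incidence number. The adjoint $d_t^*$ is given by the transposed formula. Both formulas make sense for any covariant pair $(\pi,M)$.

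Let $u(\sigma)$ be the class of the sequence $(u_n(\sigma))_n$ in an ultrapower of $I^2(V)$. Let $\calH$ be the closed span of all vectors $M(\phi)u(\sigma)$. It is separable and invariant under $\pi$ and $M$. The representation $\pi$ is continuous on $\calH$, because $u(\sigma)$ has an open stabilizer and $h\mapsto\phi^h$ is norm continuous. Since $u_n$ is supported in $\{f\ge n\}$, the action of $C(\calL)$ on $\calH$ factors through $C(\Omega)$. The cochain $u\in C^j(\calH)$ has norm one, and $d_tu=d_t^*u=0$.

By \eqref{eq:busemann} and the Iwasawa decomposition, each $G$-orbit in $\Omega$ is an orbit of the compact group $K$ that fixes $o$. So $\Omega/G=\Omega/K$ is compact and metrizable. The algebra $M(C(\Omega/G))$ commutes with $\pi$ and $M$. After disintegrating over $\Omega/G$, we may assume that $M$ is supported on a single orbit $\prod_iP_i\bs G_i$, where each $P_i$ is a proper parabolic subgroup. We still have $u\ne0$ and $d_tu=d_t^*u=0$.

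\emph{Step 2. Reduction to one factor.}
An admissible function is a sum of functions on the factors. Hence $d_t=\sum d_{t,i}$, where the coefficients of $d_{t,i}$ depend only on the $i$-th components of the cells and lie in $M(C(P_i\bs G_i))$. All coefficients commute, so \eqref{eq:laplace} holds for $d_t$. Each multihomogeneous component of $u$ is therefore annihilated by every $d_{t,i}$ and $d_{t,i}^*$.

Take a non-zero component, of multidegree $(j_1,\dots,j_l)$. Since $\sum j_i<\sum s(G_i)$, we have $j_i<s(G_i)$ for some $i$. Fixing suitable cells in the other factors gives a non-zero $\Lambda_i$-equivariant $j_i$-cochain on $X_i$ that is annihilated by $d_{t,i}$ and $d_{t,i}^*$. We drop the index $i$. Thus $G$ is almost simple, $j<s(G)$, and $M$ is supported on the orbit $P\bs G$ of an admissible function $b$. We may assume that $P\supset B$, so that $b(px)=b(x)+\lambda(p)$ for $p\in P$, with $\lambda\ge0$. The cocycle $u$ is orthogonal to all coboundaries. Hence $H^j(C^*(\calH),d_t)\ne0$.

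\emph{Step 3. Imprimitivity.}
The formula $\pi_t(h)=e(ho,o)\pi(h)$ defines a continuous, non-unitary representation of $\Lambda$ on $\calH$. Multiplying $u(\sigma)$ by $e(\sigma,o)$ transforms $\pi$-equivariant cochains into $\pi_t$-equivariant ones, and it transforms \eqref{eq:dt} into the usual differential. So $H^j_c(\Lambda,\pi_t)\ne0$.

Let $\pi'$ be the unitary representation of $G$ induced from $\pi$. It acts by right translation on functions $F\colon G\to\calH$ with $F(hg)=\pi(h)F(g)$. The formula $(M'(\phi)F)(g)=M(\phi^g)F(g)$ makes $(\pi',M')$ a system of imprimitivity on $P\bs G$. Define $e'$ and $\pi'_t(g)=e'(go,o)\pi'(g)$ from $(\pi',M')$ as above. Multiplying $F(g)$ by $e(go,o)$ identifies $\pi_t'$ with the representation induced from $\pi_t$. By Shapiro's lemma, $H^j_c(G,\pi'_t)\ne0$.

By Mackey's imprimitivity theorem \cite[Chapter 6]{Folland}, there is a unitary representation $U$ of $P$ such that $\pi'$ is right translation on the space
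\[ \bigl\{F\in L^2_\loc(G,U)\bigm|F(pg)=e^{\rho_P(p)}pF(g)\bigr\} \]
and $M'(\phi)$ is multiplication by $g\mapsto\phi(b\circ g)$. In this model
\[ (\pi'_t(g')F)(g)=e^{t(b(gg'o)-b(go))}F(gg'). \]
Multiplying $F(g)$ by $e^{tb(go)}$ therefore identifies $\pi_t'$ with the unnormalized induction of $U\otimes e^{\chi}$, where $\chi=\rho_P+t\lambda$. By Shapiro's lemma, $H^j_c(P,U\otimes e^\chi)\ne0$. As $\chi\ge\rho_P$, this contradicts Theorem~\ref{thm:parabolic}.
\end{proof}

\subsection{Changing the weight}

\begin{lemma}\label{lem:finite}
Every $t\in[0,\infty)$ has a neighborhood $J$ in $[0,\infty)$ such that $C^*_{t''}/C^*_{t'}$ is exact in degrees less than $s(G)$ for all $t'<t''$ in $J$.
\end{lemma}

\begin{proof}
Fix $j<s(G)$. Let $\delta=e^{tf}d_t^*e^{-tf}$, the adjoint of $d$ on $C_t^*$. It is a local operator with $\delta^2=0$. The local operator $D=d\delta+\delta d$ is bounded and non-negative on $C^j_t$. By Proposition~\ref{prop:gap}, $p_RDp_R\ge cp_R$ for suitable $c$ and $R$. So for small $\varepsilon>0$ the local operator
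\[ A=p_R(1-\varepsilon D)p_R \]
has norm less than one on $C^j_t$. By continuity, the same holds on $C^j_{t'}$ for all $t'$ in a neighborhood $J$ of $t$. For $t'<t''$ in $J$, the operator $1-A$ is then bijective on $C^j_{t'}$ and on $C^j_{t''}$, and hence on their quotient. On the quotient it equals $\varepsilon D$.

Now $D$ commutes with $d\delta$. A $j$-cocycle $z$ of the quotient complex thus satisfies $z=D^{-1}d\delta z=d(\delta D^{-1}z)$.
\end{proof}

\begin{lemma}\label{lem:infinite}
For large $t$, the complex $C^*_\infty/C^*_t$ is exact in degrees less than $s(G)$.
\end{lemma}

\begin{proof}
With the maps of Lemma~\ref{lem:push}, define
\[ (Tu)(g,\sigma)=u(g,T_{f\circ g}\sigma),\qquad(\Pi u)(g,\sigma)=u(g,\Pi_{f\circ g}\sigma). \]
These are local operators. In degrees less than $s(G)$, the operator $T$ is a cochain map and $d\Pi+\Pi d=1-T$. There are only finitely many orbits of cells. So by Lemma~\ref{lem:push}(3) there is $R$ such that the kernel of $A=p_RT$ is supported where $f(g\tau)\le f(g\sigma)-1$.

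By \eqref{eq:kernel}, the norm of $A$ on $C^j_t$ is $O(e^{-t})$. Hence $1-A$ is bijective on $C^j_t$ for large $t$. It is also bijective on $C^j_\infty$: the cochain $A^nu$ is supported in $\{f\ge n\}$, so the series $\sum A^nu$ is locally finite. It follows that $1-T$ is bijective on $C^j_\infty/C^j_t$ for $j<s(G)$. A $j$-cocycle $z$ of the quotient complex satisfies $(1-T)z=d\Pi z$, and therefore $z=d\bigl((1-T)^{-1}\Pi z\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
Take $t$ as in Lemma~\ref{lem:infinite}. By Lemma~\ref{lem:finite} and compactness, there are $0=t_0<\dots<t_m=t$ such that each $C^*_{t_{i+1}}/C^*_{t_i}$ is exact in degrees less than $s(G)$. So $C^*_\infty/C^*_0$ has a finite filtration whose successive quotients are exact in these degrees.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
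The inequality $s(G)\ge r(G)$ is Proposition~\ref{prop:sr}. If $\Gamma$ is uniform, then $I^2(V)=I^2_\loc(V)$ and there is nothing more to prove.

Let $\Gamma$ be non-uniform. If $\Gamma'<\Gamma$ has finite index, then $V$ is a direct summand of the representation induced from $V|_{\Gamma'}$. So the inclusion $I^2(V)\subset I^2_\loc(V)$ is a direct summand of the corresponding inclusion for $\Gamma'$. By Proposition~\ref{prop:height} we may therefore assume that $\Gamma$ has a height function. By Theorem~\ref{thm:quotient} and the long exact sequence, the map
\[ H^j_c(\Lambda,I^2(V))\to H^j_c(\Lambda,I^2_\loc(V)) \]
is bijective for $j<s(G)$ and injective for $j=s(G)$. Restriction and transfer exhibit the corresponding map for $G$ as a retract of this one. So it has the same properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We have $I^2(V)\cong V\oplus U$ with $U=L^2_0(\Gamma\bs G)\,\bar\otimes\,V$. The injectivity follows from Theorem~\ref{thm:B}. For the bijectivity it suffices to show that $H^j_c(G,U)=0$ for $j<r(G)$.

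Since $\Gamma$ is irreducible, $L^2_0(\Gamma\bs G)$ has no $G_i$-invariant vectors. By the Howe--Moore theorem it is mixing for $G_i$, and then so is $U$. In particular $U^{G_i}=0$, which settles the case $r(G)=1$. If $r(G)>1$, then no $G_i$ has almost invariant vectors in $U$. This is clear if $G$ has property T, and in characteristic zero it is \cite[Theorem 4.14 and Corollary 4.15]{BS}. Now apply Proposition~\ref{prop:G}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $V$ be a unitary $\Gamma$-representation and let $j<r_0(G)$. Since $I^2(V)^G\cong V^\Gamma$, Theorem~\ref{thm:B} and Proposition~\ref{prop:G}(1) give
\[ H^j(\Gamma,V)\cong H^j_c(G,I^2(V))\cong H^j_c(G,V^\Gamma). \]
This proves the last assertion. Together with Proposition~\ref{prop:G}(1), it shows that both $G$ and $\Gamma$ have $(T_n)$ for $n<r_0(G)$.

For the converse, put $j=r_0(G)$ and choose $i$ with $r(G_i)=j$. Let $U$ be a non-trivial irreducible unitary representation of $G_i$ with $H^j_c(G_i,U)\ne0$. Regard $U$ as a representation of $G$. Then $H^j_c(G,U)\ne0$, as $G_i$ is a retract of $G$. The projection of $\Gamma$ to $G_i$ is unbounded, so $U^\Gamma=0$ by the Howe--Moore theorem. Since $j\le s(G)$, Theorem~\ref{thm:C} gives $H^j(\Gamma,U)\ne0$. Thus neither $G$ nor $\Gamma$ has $(T_j)$.
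\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The $G_i$-invariant vectors of an induced representation correspond to the vectors on which the $\Gamma$-action extends continuously to $G/G_i$, see \cite[Proposition 5.1]{BBHP}. Hence $U=I^2(V_0^\perp)$ satisfies $U^{G_i}=0$ for all $i$. By Proposition~\ref{prop:G}(2), the zero class is dense in $H^j_c(G,U)$. By Theorem~\ref{thm:B} this space maps continuously onto $H^j(\Gamma,V_0^\perp)$. So $\bar H^j(\Gamma,V_0^\perp)=0$.

If $G$ has property T, then $H^j_c(G,U)=0$ by Proposition~\ref{prop:G}(3), and so $H^j(\Gamma,V_0^\perp)=0$. It remains to apply Theorem~\ref{thm:C} to $V_0$.
\end{proof}

\appendix

\section{The invariants $r(G)$ and $s(G)$}\label{sec:appendix}

\begin{prop}\label{prop:sr}
Every semisimple group $G$ satisfies $s(G)\ge r(G)$.
\end{prop}

Both sides are additive, and they agree for non-archimedean factors. So let $G$ be an almost simple Lie group with Lie algebra $\fg$. Let $\fm\oplus\fa$ be the centralizer of $\fa$. Extend $\fa$ to a Cartan subalgebra, and choose positive roots of $\fg_\bbC$ compatibly with $\fn$. Their half sum is $\varrho=\rho_B+\rho_\fm$. We write $\langle\,,\rangle$ and $|\cdot|$ for the form on weights dual to the Killing form.

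By Kostant's theorem \cite{Kostant61}, every $\fa$-weight of $H_q(\fn,\bbC)$ is the restriction of a weight $\nu=\varrho-w\varrho$, where $w$ is an element of length $q$ in the Weyl group of $\fg_\bbC$. Such a weight is a sum of $q$ distinct positive roots. From $|\varrho-\nu|=|\varrho|$ we get
\begin{equation}\label{eq:kostant}
|\nu|^2=2\langle\nu,\varrho\rangle.
\end{equation}

\begin{lemma}\label{lem:bounds}
We have $4\langle\nu,\rho_B\rangle\le q$. If $\nu|_\fa\ge\rho_P$ for a proper parabolic subgroup $P$, then $q\ge4|\rho_P|^2$ and $q\ge\rank G$.
\end{lemma}

\begin{proof}
The eigenvalues of the Casimir operator on $\wedge^q\fg_\bbC$ are at most $q$ \cite[Theorem 5]{Kostant65}. The weight $\nu$ occurs in a constituent of $\wedge^q\fg_\bbC$, say of highest weight $\mu$. So for every Weyl conjugate $\varrho'$ of $\varrho$,
\[ |\nu|^2+2\langle\nu,\varrho'\rangle=|\nu+\varrho'|^2-|\varrho|^2\le|\mu+\varrho|^2-|\varrho|^2\le q. \]
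Take $\varrho'=\rho_B-\rho_\fm$. With \eqref{eq:kostant} this gives $4\langle\nu,\rho_B\rangle\le q$.

If $\nu|_\fa\ge\rho_P$, then $\langle\nu,\rho_B\rangle\ge\langle\rho_P,\rho_B\rangle=|\rho_P|^2$, because $\rho_B$ is dominant. Moreover, by \eqref{eq:positive} every simple restricted root occurs in $\nu|_\fa$. A reduced word for $w$ must then contain, for each of them, a reflection in a simple root that restricts to it. Hence $q\ge\rank G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sr}]
Let $q=s(G)$, and choose $\nu$ and $P$ with $\nu|_\fa\ge\rho_P$. Enlarging $P$ decreases $\rho_P$, so we may assume that $P$ is maximal.

We use the values of $r(G)$ in \cite[Table 8.2]{VZ} and \cite[Appendix A]{BS}, and only as upper bounds. For the split group $E_6^6$ the value listed there is $13$, but in fact $r(E_6^6)\le11$. To see this, take the subgroup locally isomorphic to $\SL_2(\bbR)\times\SL_6(\bbR)$. The circle $\SO(2)$ in the first factor defines a $\theta$-stable parabolic subalgebra whose Levi subgroup is locally $\SO(2)\times\SL_6(\bbR)$. The symmetric spaces of $E_6^6$ and $\SL_6(\bbR)$ have dimensions $42$ and $20$. By \cite[Theorem 3.3]{VZ}, the associated representation has cohomology in degree $(42-20)/2=11$.

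For $\SL_n(\bbR)$, $\SL_n(\bbC)$, $\SU(a,b)$, $\SO(a,b)$ and $\Sp_{2n}(\bbR)$ we have $r(G)=\rank G$, and Lemma~\ref{lem:bounds} applies. For $\SL_n(\mathbb H)$ and the stabilizer $P$ of a $k$-dimensional quaternionic subspace, it gives $q\ge 4|\rho_P|^2=2k(n-k)\ge2n-2\ge r(G)$.

For the other groups we use the form $(\,,)$, with norm $\norm\cdot$, in which long roots of a complex simple Lie algebra have square length $2$. Thus $|\mu|^2=\norm\mu^2/2h^\vee$, where $h^\vee$ is the dual Coxeter number. Let $m$ be the minimum of $\norm{\rho_Q}^2$ over the maximal parabolic subalgebras $Q$ of the complex algebra, and put $\kappa=2m/h^\vee$. Lemma~\ref{lem:bounds} gives $q\ge\kappa$ for a real form and $q\ge2\kappa$ for the complex group.

For the stabilizer of an isotropic $k$-plane, $\norm{\rho_Q}^2$ equals $k(N-1-k)^2/4$ in $\mathfrak{so}_N$ and $k(2n+1-k)^2/8$ in $\mathfrak{sp}_{2n}$. In the ranges below, both are least for $k=1$. For the exceptional types use $\norm{\rho_Q}^2=\norm\varrho^2-\norm{\varrho_L}^2$, where $L$ is the Levi subalgebra, and $\norm\varrho^2=h^\vee\dim\fg/12$. The last two columns of the table give upper bounds for $r(G)$.

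\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|l|}
\hline
Type & $h^\vee$ & $m$ & $\kappa$ & complex & real forms\\
\hline\hline
$\mathfrak{so}_N$, $N\ge7$ & $N-2$ & $\frac{(N-2)^2}4$ & $\frac{N-2}2$ & $N-2$ & $\SO^*(N)$: $\frac N2-1$\\
$\mathfrak{sp}_{2n}$, $n\ge2$ & $n+1$ & $\frac{n^2}2$ & $\frac{n^2}{n+1}$ & $2n-1$ & $\Sp(a,n-a)$: $n$\\
$E_6$ & $12$ & $48$ & $8$ & $16$ & split: $11^\dagger$; others: $8$\\
$E_7$ & $18$ & $\frac{243}2$ & $\frac{27}2$ & $27$ & split: $15^\dagger$; others: $12$\\
$E_8$ & $30$ & $\frac{841}2$ & $\frac{841}{30}$ & $57$ & split: $29$; other: $24$\\
$F_4$ & $9$ & $\frac{121}4$ & $\frac{121}{18}$ & $15^\dagger$ & split: $8^\dagger$; other: $4$\\
$G_2$ & $4$ & $\frac{25}6$ & $\frac{25}{12}$ & $5$ & split: $3$\\
\hline
\end{tabular}
\end{center}

Since $q$ is an integer, this proves $q\ge r(G)$ except in the four cases marked $\dagger$. For these we use that distinct roots $\beta,\beta'$ satisfy $(\beta,\beta')\le1$. By \eqref{eq:kostant}, for a split group,
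\begin{equation}\label{eq:quadratic}
2\norm{\rho_P}^2\le2(\nu,\varrho)=\norm\nu^2\le q(q+1).
\end{equation}
This gives $q\ge16$ for $E_7^7$ and $q\ge8$ for $F_4^4$.

\emph{The group $E_6^6$.} If the Levi subgroup of $P$ is not of type $D_5$, then $\norm{\rho_P}^2\ge121/2$, and \eqref{eq:quadratic} gives $q\ge11$. Otherwise, up to the diagram symmetry, $\rho_P=6\omega_1$ in Bourbaki's numbering, and \eqref{eq:quadratic} gives $q\ge10$. Suppose that $q=10$. Write $\nu=\rho_P+\eta$, where $\eta=\sum\eta_i\alpha_i$ and $\eta_i\ge0$. The coefficient of $\alpha_1$ is $8$ in $\rho_P$ and at most $1$ in every root, so $\eta_1\le2$.

Roots with pairwise products $1$ are linearly independent, so there are at most six of them. Among the ten roots that sum to $\nu$, at least four pairs therefore have product at most $0$. Hence
\[ 96+2\sum\eta_i=2(\nu,\varrho)=\norm\nu^2\le110-8. \]
Thus $\sum\eta_i\le3$ and $\norm\eta^2\le18$. But then $\norm\nu^2=48+12\eta_1+\norm\eta^2\le90<96$, a contradiction.

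\emph{The group $F_4(\bbC)$.} Here $\nu|_\fa=\nu_1+\nu_2\ge2\rho_Q$, where $Q$ is a maximal parabolic subalgebra of $F_4$. Each $\nu_i$ has the form $\varrho-w_i\varrho$ for $F_4$, with $w_i$ of length $q_i$, where $q_1\le q_2$ and $q_1+q_2=q$. The table gives $q\ge14$. Suppose that $q=14$. The inequality $\norm{\nu_1}^2\le q_1(q_1+1)$, together with the first assertion of Lemma~\ref{lem:bounds} for $\nu_2$ and the split form, gives
\[ \frac{121}2\le(\nu_1,\varrho)+(\nu_2,\varrho)\le\frac{q_1(q_1+1)}2+\frac{9(14-q_1)}2=63-\frac{q_1(8-q_1)}2. \]
This fails for $1\le q_1\le7$. If $q_1=0$, evaluate $\nu_2\ge2\rho_Q$ on the fundamental coweight that defines $Q$. It follows that every root in the nilradical of $Q$ occurs among the roots that sum to $\nu_2$. There are at least $15$ such roots, a contradiction.
\end{proof}

\end{document}
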